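\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\les}{\lesssim}
\newcommand{\pa}{\partial}
\newcommand{\Lb}{\underline L}
\newcommand{\Kb}{\underline K}
\newcommand{\ab}{\underline\alpha}
\newcommand{\NN}{\mathcal N^-(p)}
\newcommand{\Dn}{\mathcal D_{\rm near}}
\newcommand{\Df}{\mathcal D_{\rm far}}
\newcommand{\EE}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Decay of large Yang--Mills fields with charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
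This paper establishes pointwise decay for solutions of the Yang--Mills equations
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0
\end{equation}
on Minkowski space $\R^{3+1}$ whose initial data are large, have no symmetry, and carry arbitrary electric and magnetic charges. Here $F$ is the curvature of a connection $A$ with compact structure group $G$, and $D=\pa+[A,\cdot\,]$. We write $\mathfrak g$ for the Lie algebra of $G$. Smooth data lead to global smooth solutions, by Eardley and Moncrief \cite{EM} and Chru\'sciel and Shatah \cite{CS}. The question is how these solutions behave as $t\to\infty$.

To see why charges cannot be ignored, consider first the usual way of solving the Gauss constraint $D^jE_j=0$. One prescribes $A$ and a field $E'$ with compact support, and sets $E=E'+Df$, where $f$ vanishes at infinity and $D^jD_jf=-D^jE_j'$. Since $f$ is harmonic for large $r=|x|$,
\begin{equation}\label{tail}
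E=q\,\frac{x}{r^3}+O(r^{-3}),\qquad q\in\mathfrak g .
\end{equation}
The charge $q$ depends linearly on $E'$, and for non-abelian $G$ it is in general not zero. When $q\neq0$ the weighted energy
\begin{equation}\label{weighted}
\int_{\R^3}(1+r)^\gamma|F|^2\,dx
\end{equation}
is finite only for $\gamma<1$. The exponent $\gamma=1$ is the scale invariant one, and the existing large data theory without symmetry lies on the other side of it.

For $\gamma=2$, Glassey and Strauss \cite{GlS} proved decay of the local energy. The conformal method of Christodoulou \cite{Ch} and of Choquet-Bruhat, Paneitz and Segal \cite{CPS} gives pointwise decay for data which fall off still faster. Georgiev and Schirmer \cite{GeS} obtained decay for large spherically symmetric fields. The closest result to ours is due to Wei, Yang and Yu \cite{WYY}. They prove pointwise decay for large Yang--Mills--Higgs fields in the future of a hyperboloid, and in all of Minkowski space for data in weighted spaces with any $\gamma>1$. This last condition still excludes \eqref{tail}.

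Charges are understood for the abelian Maxwell--Klein--Gordon system, through the work of Lindblad and Sterbenz \cite{LS} for small data and of Yang and Yu \cite{YY} for large data; see also \cite{WYY}. There one subtracts the Coulomb field from $F$, which is possible because Maxwell's equations are linear. For \eqref{YM} the subtraction does not leave a system with a positive energy. In fact non-abelian Coulomb and monopole fields can be unstable \cite{Ma}, \cite{BN}. To our knowledge no pointwise decay was known for large charged Yang--Mills fields without symmetry.

We prove that if the data approach a Coulomb field of any strength, with a relative error $O(r^{-\epsilon})$, then for some $\kappa>0$
\begin{equation}\label{intro}
|F(t,x)|\les\frac1{(1+t+r)(1+|t-r|)^{1+\kappa}}+\frac{\mathbf 1_{r>t}}{(1+t+r)^2},\qquad t\ge0 .
\end{equation}
Thus $F$ decays uniformly like $t^{-1}$, as a free wave does, and inside the light cone no field of Coulomb size is left behind. The precise statement is Theorem \ref{main}.

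The proof rests on the gauge invariant Kirchhoff--Sobolev parametrix of Klainerman and Rodnianski \cite{KR}. It expresses a field at a point $p$ by integrals over the past null cone of $p$ alone, with error terms that are controlled by the flux of curvature through that cone. We combine it with weighted fluxes through backward cones, an idea taken from \cite{Y} and \cite{WYY}. There are three steps.
\begin{enumerate}
\item We show that the solution stays close to the Coulomb field in a far zone $r-t\ge(t+r)^{1-\delta}$. Any instability costs at most a power of $(t+r)/(r-t)$, which is harmless there when $\delta$ is small.
\item We cut off the weighted energy inside the far zone. The part of the Coulomb field which survives the cutoff has finite weighted energy for some $\gamma>1$. This gives a positive, subcritical flux bound on every backward cone, and nothing has to be subtracted.
\item We apply the parametrix to three scalars, obtained by contracting $F$ with solutions of the twistor equation\footnote{This is Penrose's spin lowering, see \cite[Chapter 6]{PR}.} adapted to $p$. The result is a linear integral inequality for a weighted norm of $F$, which closes at the rate $t^{-1}$ without loss. No derivative of $F$ is estimated outside the far zone.
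\end{enumerate}

\section{Basic definitions and main result}
\subsection{Null decomposition}
The metric has signature $(-,+,+,+)$ and $\Box=D^\mu D_\mu$. We fix an invariant scalar product on $\mathfrak g$ and extend its norm to a Hermitian norm on $\mathfrak g\otimes\C$. Norms of tensors refer to Cartesian components. Set
\[
u=t-r,\quad v=t+r,\quad\omega=x/r,\quad L=\pa_t+\pa_r,\quad\Lb=\pa_t-\pa_r,
\]
and $\jb y=(1+y^2)^{1/2}$. We work in $t\ge0$, so that $|u|\le v$. If $e_1,e_2$ is an orthonormal frame tangent to the spheres of constant $t$ and $r$, the null components of $F$ are
\[
\alpha_a=F(L,e_a),\quad\ab_a=F(\Lb,e_a),\quad\rho=F(\pa_t,\pa_r),\quad\sigma=F(e_1,e_2).
\]
The energy-momentum tensor
\[
T_{\mu\nu}=\langle F_{\mu\lambda},F_\nu{}^\lambda\rangle-\tfrac14g_{\mu\nu}\langle F_{\lambda\beta},F^{\lambda\beta}\rangle
\]
is trace free and divergence free, and it is non-negative on pairs of future causal vectors. Moreover
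\[
T(L,L)=|\alpha|^2,\qquad T(L,\Lb)=|\rho|^2+|\sigma|^2,\qquad T(\Lb,\Lb)=|\ab|^2 .
\]
From \eqref{YM} and the Bianchi identity one has, with signs that will not matter,
\begin{equation}\label{nulleq}
D_L(r^2\rho)=\pm r^2\dv\alpha,\qquad D_L(r^2\sigma)=\pm r^2\operatorname{curl}\alpha,
\end{equation}
where $\dv$ and $\operatorname{curl}$ are the gauge covariant operators on the spheres.

\subsection{Coulomb fields}
Let $\XX=\{t\ge0,\ r\ge\max(t,1)\}$. By a \emph{Coulomb field} we mean a smooth Yang--Mills connection $A^\circ$, on a principal $G$-bundle over $\XX$, with the following property.

\medskip
{\bf A1.} {\it Its curvature satisfies $|(D^\circ)^kF^\circ|\les r^{-2-k}$ for $k\le3$, and $\alpha^\circ=0$ on $t=r$.}
\medskip

The basic example is the dyon
\[
F^\circ=q\,r^{-2}\,dt\wedge dr+q'\,\mathrm{vol}_{\Sp},
\]
where $q,q'$ lie in the Lie algebra of a maximal torus and $\exp(4\pi q')=1$. The condition on $\alpha^\circ$ says that the contraction of $F^\circ$ with $x^\mu\pa_\mu$ vanishes when pulled back to the cone $t=r$. It is therefore Lorentz invariant. Hence any finite sum of dyons in a common torus, moving through the origin with different velocities, also satisfies {\bf A1}. In particular the leading term of the data may depend on the angle.

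Let $A$ be a smooth solution of \eqref{YM} on $t\ge0$, and put $E_j=F_{0j}$. We denote by $\nabla^\circ$ the spatial part of $D^\circ$. Our assumption on the data is the following.

\medskip
{\bf A2.} {\it There are a Coulomb field $A^\circ$, a number $\epsilon>0$, and an identification of the two bundles over $\{t=0,\ r\ge1\}$, such that on this set}
\begin{align*}
|(\nabla^\circ)^k(A_j-A_j^\circ)|&\les r^{-1-k-\epsilon},\qquad k\le4,\\
|(\nabla^\circ)^k(E_j-E_j^\circ)|&\les r^{-2-k-\epsilon},\qquad k\le3 .
\end{align*}

None of the constants in {\bf A1} and {\bf A2} is required to be small. The data described before \eqref{tail} satisfy {\bf A2} with $\epsilon=1$.

\subsection{Statement of the result}
\begin{theorem}\label{main}
Let $G$ be a compact Lie group, and let $A$ be a smooth solution of \eqref{YM} on $t\ge0$ whose data satisfy {\bf A2}. Then there are $\kappa>0$ and $C<\infty$ such that, for all $t\ge0$,
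\begin{align*}
|\ab|&\le C\jb v^{-1}\jb u^{-1-\kappa}+C\,\mathbf 1_{r>t}\,\jb v^{-2},\\
|\rho|+|\sigma|&\le C\jb v^{-\frac{3+\kappa}2}\jb u^{-\frac{1+\kappa}2}+C\,\mathbf 1_{r>t}\,\jb v^{-2},\\
|\alpha|&\le C\jb v^{-2-\kappa}+C\,\mathbf 1_{r>t}\,\jb u\jb v^{-3}.
\end{align*}
The exponent $\kappa$ depends only on $G$, $\epsilon$ and the constants in {\bf A1}. In particular \eqref{intro} holds, and $|F|\les\jb v^{-1}\jb u^{-1}$ everywhere.
\end{theorem}

\begin{remark}
The rate $v^{-1}$ along outgoing cones is that of free Maxwell fields. The term $v^{-2}$ cannot be dropped when $A^\circ$ is a non-zero dyon, by \eqref{close} below. We do not claim that $\kappa$, or the rates for $\alpha,\rho,\sigma$ near the light cone, are optimal.
\end{remark}

From now on, implicit constants may depend on the solution and on $A^\circ$, unless we say otherwise. They never depend on the vertex $p$ of the cone under consideration.

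\section{Derivation of the integral inequality}
\subsection{Reduction to scalar wave equations}
Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices. Put $H_j=-\frac12\varepsilon_{jkl}F_{kl}$ and $\Phi=(E_j+iH_j)\tau_j$. Equation \eqref{YM} and the Bianchi identity combine into
\begin{equation}\label{weyl}
(D_t+\tau_jD_j)\Phi=0 .
\end{equation}
Applying $D_t-\tau_jD_j$ gives
\begin{equation}\label{boxPhi}
\Box\Phi=\tau_j[E_j+iH_j,\Phi],\qquad\text{that is,}\qquad(\Box\Phi)^a{}_b=[\Phi^a{}_c,\Phi^c{}_b].
\end{equation}
For $\xi,\eta\in\C^2$ define
\[
\phi(\xi,\eta)=\det(\xi,\Phi\eta),\qquad\ell_\xi=|\xi|^2\pa_t+(\xi^*\tau_j\xi)\,\pa_j .
\]
The form $\phi$ is symmetric because $\Phi$ is trace free, and $\ell_\xi$ is a future null vector. We have the standard identity\footnote{Both sides are symmetric bilinear forms in $\ell_\xi,\ell_\eta$. By rotation it suffices to compare them when $\xi,\eta$ belong to the standard basis of $\C^2$. There $\phi$ takes the values $\alpha_1+i\alpha_2$, $-(E_3+iH_3)$ and $-(\ab_1-i\ab_2)$, computed with $L=\pa_t+\pa_3$.}
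\begin{equation}\label{Tphi}
T(\ell_\xi,\ell_\eta)=|\phi(\xi,\eta)|^2 .
\end{equation}
Let $X=t+x^j\tau_j$. A \emph{twistor field} is a function $\eta=\xi_0+X\xi_1$ with constant $\xi_0,\xi_1\in\C^2$.

\begin{lemma}\label{lower}
Let $\eta,\eta'$ be twistor fields and $\psi=\phi(\eta,\eta')$. At every point, and for every basis $o,\iota$ of $\C^2$,
\begin{equation}\label{scalar}
\det(o,\iota)\,\Box\psi=[\phi(\eta,\iota),\phi(o,\eta')]-[\phi(\eta,o),\phi(\iota,\eta')].
\end{equation}
\end{lemma}
\begin{proof}
Write $\eta=\xi_0+X\xi_1$ and $\eta'=\xi_0'+X\xi_1'$. We use $\det(\tau_j\xi,\xi')=-\det(\xi,\tau_j\xi')$ and $\tau_j\Phi\tau_j=-\Phi$. Together with \eqref{weyl} these give
\begin{align*}
(D^\mu\phi)(\pa_\mu\eta,\eta')&=-\det\big(\xi_1,((D_t+\tau_jD_j)\Phi)\eta'\big)=0,\\
\phi(\pa^\mu\eta,\pa_\mu\eta')&=-\det\big(\xi_1,(\Phi+\tau_j\Phi\tau_j)\xi_1'\big)=0 .
\end{align*}
By symmetry $(D^\mu\phi)(\eta,\pa_\mu\eta')=0$ as well. Thus $\Box\psi=\det(\eta,(\Box\Phi)\eta')$. It remains to insert $\det(o,\iota)\Phi\eta'=\phi(o,\eta')\iota-\phi(\iota,\eta')o$ in \eqref{boxPhi}.
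\end{proof}

\subsection{The Kirchhoff--Sobolev formula}
Let $p=(t_p,x_p)$. We parametrize the part $\NN$ of its past null cone in $t\ge0$ by
\[
(t_p-s,\ x_p+s\vartheta),\qquad0\le s\le t_p,\quad\vartheta\in\Sp .
\]
The future directed generator is $\ell=\pa_t-\vartheta^j\pa_j$. We set
\[
d\mu=s\,ds\,d\vartheta,\qquad a(s,\vartheta)=\int_0^ss'\,T(\ell,\ell)^{1/2}(s',\vartheta)\,ds' .
\]
The next proposition is the Minkowski case of the formula in \cite[Section 4]{KR}. We include the proof because we need to know that the two error terms which are linear in $F$ cancel.

\begin{proposition}\label{KS}
Let $\psi$ be a smooth $\mathfrak g\otimes\C$-valued function which vanishes near $t=0$. Then
\begin{equation}\label{KSineq}
|\psi(p)|\les\int_{\NN}\big(|\Box\psi|+s^{-2}a^2|\psi|\big)\,d\mu .
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $\psi$ is $\mathfrak g$-valued. Use polar coordinates $(s,\vartheta)$ about $x_p$ in space. Put $K=\pa_s-\pa_t=-\ell$, $\Kb=\pa_s+\pa_t$ and $e=F(\pa_t,\pa_s)$. In this proof $D_c$, $\dv$ and $\Delta$ denote gauge covariant operators in $\vartheta$, for the metric of the unit sphere. Then
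\begin{equation}\label{polar}
s\,\Box\psi=D_KD_{\Kb}(s\psi)+s[e,\psi]+s^{-1}\Delta\psi .
\end{equation}
Given a unit vector $J\in\mathfrak g$, define $B$ on $\NN$ by $D_KB=0$ and $B(p)=J$. Pair \eqref{polar} with $B$ and integrate with respect to $ds\,d\vartheta$. After integration by parts we obtain
\begin{equation}\label{KSid}
4\pi\langle\psi(p),J\rangle=-\int_{\NN}\langle\Box\psi,B\rangle\,d\mu+\int_{\NN}s^{-2}\langle\psi,Q\rangle\,d\mu,
\end{equation}
where $Q=\Delta B-s^2[e,B]$.

Let $\beta_c=F(K,\pa_{\vartheta^c})$, so that $|\beta|=s\,T(\ell,\ell)^{1/2}$. Commuting derivatives with the transport equation gives
\[
D_KD_cB=[\beta_c,B],\qquad D_K\Delta B=[\dv\beta,B]+2[\beta^c,D_cB].
\]
The $t$ and $s$ components of \eqref{YM} read
\[
\dv F(\pa_t,\cdot)=-D_s(s^2e),\qquad\dv F(\pa_s,\cdot)=-s^2D_te .
\]
Hence $\dv\beta=D_K(s^2e)$, and $D_KQ=2[\beta^c,D_cB]$. Both $D_cB$ and $Q$ vanish at $s=0$, and $|B|=1$. It follows that $|D_cB|\les a$ and $|Q|\les a^2$. Now \eqref{KSineq} follows from \eqref{KSid}.
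\end{proof}

\subsection{Geometry of the cone}
We assume from now on that $r_p>0$, and we write $d=v_p-u_p=2r_p$ and $U=\jb{u_p}$.

\begin{lemma}
On $\NN$ we have $u\le u_p$ and $|u_p|\le v\le v_p$. Moreover
\begin{gather}
s\,\ell(u)=\frac{(u_p-u)(v_p-u)}{v-u},\qquad s\,\ell(v)=\frac{(v-u_p)(v_p-v)}{v-u},\label{lu}\\
v_p(v-u)\le2v(v_p-u),\label{ratio}\\
v\,(1-\omega\cdot\omega_p)\les U+\jb u .\label{angle}
\end{gather}
For a function $g\ge0$ of $u$ and $v$,
\begin{equation}\label{measure}
\int_{\NN}g\,d\mu=\frac\pi d\int_{|u_p|}^{v_p}\int_{-v}^{u_p}g\,(v-u)\,du\,dv .
\end{equation}
Finally, if $\theta>0$ and $\max(1,|u_p|)\le Y\le v_p$, then
\begin{equation}\label{avg}
\frac1d\int_Y^{v_p}v^{-1-\theta}\,dv\les_\theta v_p^{-1}Y^{-\theta}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\ell(u)=1+\vartheta\cdot\omega\ge0$ and $\ell(v)=1-\vartheta\cdot\omega\ge0$. The identity $r_p^2=r^2+s^2-2rs\,\vartheta\cdot\omega$ gives \eqref{lu}. Hence $u\le u_p\le v\le v_p$, and also $v\ge-u\ge-u_p$.

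For \eqref{ratio}, note that $1-u/v\le1-u/v_p$ if $u\ge0$, while $1-u/v\le2$ if $u<0$. Next,
\[
2rr_p(1-\omega\cdot\omega_p)=s^2-(r-r_p)^2=(u_p-u)(v_p-v)\le2r_p(u_p-u).
\]
Since $v=2r+u$, this implies \eqref{angle}.

For fixed $s$, integration in the azimuth about $x_p$ turns $d\vartheta$ into $2\pi r\,dr/(r_ps)$. This gives \eqref{measure}. In \eqref{avg}, either $d\ge v_p/2$, or else $Y\ge u_p\ge v_p/2$ and the interval of integration has length at most $d$. The bound is clear in both cases.
\end{proof}

\subsection{The weighted norm}
Let $1<\gamma<2$; its value is fixed in \eqref{param} below. Put
\[
h(y)=\jb y^\gamma,\qquad Z=h(v)L+h(u)\Lb .
\]
This is a smooth future timelike vectorfield, of the fractional Morawetz type used in \cite{LS}. The quantity we shall estimate is
\begin{equation}\label{FZ}
|F|_Z^2:=T(Z,Z)=h(v)^2|\alpha|^2+2h(u)h(v)(|\rho|^2+|\sigma|^2)+h(u)^2|\ab|^2 .
\end{equation}

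Let $f_\pm(\omega)$ be unit eigenvectors of $\omega^j\tau_j$ with eigenvalues $\pm1$. They are chosen locally on $\Sp$, and their phases will play no role. Then
\[
\ell_{f_+}=L,\quad\ell_{f_-}=\Lb,\qquad Xf_+=vf_+,\quad Xf_-=uf_- .
\]
We write $\xi=\xi^+f_++\xi^-f_-$, and $\phi_{++},\phi_{+-},\phi_{--}$ for the components of $\phi$ in this basis. By \eqref{Tphi} their norms are $|\alpha|$, $(|\rho|^2+|\sigma|^2)^{1/2}$ and $|\ab|$. At each point of space-time define
\[
\|\xi\|^2=\frac{|\xi^+|^2}{h(v)}+\frac{|\xi^-|^2}{h(u)}=\frac12\Big(\frac{\ell_\xi(v)}{h(v)}+\frac{\ell_\xi(u)}{h(u)}\Big).
\]
By \eqref{Tphi} and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\phi(\xi,\eta)|\le T(Z,\ell_\xi)^{1/2}\|\eta\|\le|F|_Z\,\|\xi\|\,\|\eta\| .
\end{equation}

To the vertex $p$ we attach the twistor fields
\[
\eta_1=h(u_p)^{1/2}f_-(\omega_p),\quad
\eta_2=\frac{h(v_p)^{1/2}}{v_p}Xf_+(\omega_p),\quad
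\eta_3=\begin{cases}u_p^{-1}X\eta_1,&|u_p|\ge1,\\ \eta_1,&|u_p|<1,\end{cases}
\]
and the scalars
\[
\psi_1=\phi(\eta_2,\eta_2),\qquad\psi_2=\phi(\eta_1,\eta_2),\qquad\psi_3=\phi(\eta_1,\eta_3).
\]
Since $\eta_3(p)=\eta_1$, we have $|F|_Z^2=|\psi_1|^2+2|\psi_2|^2+|\psi_3|^2$ at $p$. On $\NN$ define
\[
m=\Big(\frac{U+\jb u}{\jb u}\Big)^{\gamma/2},\qquad
k_1=\Big(\frac{T(Z,\ell)}{h(v)\ell(u)+h(u)\ell(v)}\Big)^{1/2},\qquad k_2=\frac{a^2}{s^2}.
\]

\begin{proposition}\label{ineq}
On $\NN$ we have, for $i=1,2,3$,
\begin{equation}\label{psibounds}
|\psi_i|\les m|F|_Z,\qquad|\Box\psi_i|\les k_1m|F|_Z .
\end{equation}
Consequently, if $\chi\ge0$ is smooth, vanishes near $t=0$, and $\chi(p)=1$, then
\begin{equation}\label{master}
|F|_Z(p)\les\sum_{i=1}^3\int_{\NN}\big|[\Box,\chi]\psi_i\big|\,d\mu+\int_{\NN}\chi\,(k_1+k_2)\,m\,|F|_Z\,d\mu .
\end{equation}
\end{proposition}
\begin{proof}
Since $h(u)\le h(v)$, we have $\|\eta_1\|^2\le(U/\jb u)^\gamma$. Since $y^2/h(y)$ increases with $|y|$ and $|u|\le v\le v_p$, we have $\|\eta_2\|\le1$.

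Suppose $|u_p|\ge1$. The $f_+(\omega)$ component of $f_-(\omega_p)$ has squared modulus $\zeta=\frac12(1-\omega\cdot\omega_p)\le1$. Using $\zeta v^{2-\gamma}\le(\zeta v)^{2-\gamma}$ and \eqref{angle}, we find
\[
\|\eta_3\|^2\les U^{\gamma-2}\big(\zeta v^{2-\gamma}+\jb u^{2-\gamma}\big)\les\Big(\frac{U+\jb u}U\Big)^{2-\gamma}\le\Big(\frac{U+\jb u}U\Big)^{\gamma}.
\]
If $|u_p|<1$, then $\|\eta_3\|=\|\eta_1\|\les1$. In all cases $\|\eta\|\,\|\eta'\|\les m$ for each of the three pairs $(\eta,\eta')$ that define the $\psi_i$. The first bound in \eqref{psibounds} now follows from \eqref{CS}.

For the second, choose $\xi$ with $\ell_\xi=\ell$. Apply \eqref{scalar} with a basis $o,\iota$ which is orthonormal for $\|\cdot\|$ and has $o=\xi/\|\xi\|$. Then $|\det(o,\iota)|^2=h(u)h(v)$, and each bracket contains a factor $\phi(o,\cdot)$. By \eqref{CS},
\[
|\Box\psi_i|\les\frac{T(Z,\ell)^{1/2}}{\|\xi\|\,(h(u)h(v))^{1/2}}\,m|F|_Z=\sqrt2\,k_1m|F|_Z .
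\]
Finally \eqref{master} follows from Proposition \ref{KS} applied to $\chi\psi_i$.
\end{proof}

\section{The far zone and the flux of curvature}
\subsection{Persistence of the Coulomb field}
\begin{proposition}\label{far}
There are $0<\delta\le\frac12$ and $T_0\ge1$ such that in the region
\[
\Df=\{t\ge0,\ v\ge T_0,\ u\le-v^{1-\delta}\}
\]
we have
\begin{gather}
|F|+v|DF|\les v^{-2},\label{far1}\\
|\phi_{++}|+v|D_L\phi_{++}|+v^{-1}|D_L(r^2\phi_{+-})|\les|u|\,v^{-3}.\label{far2}
\end{gather}
The number $\delta$ depends only on $G$, $\epsilon$ and the constants in {\bf A1}.
\end{proposition}
\begin{proof}
Extend the identification of the two bundles to $\XX$ by parallel transport along $\pa_t$ for both connections. Then $W=A-A^\circ$ has $W_0=0$. With $\Psi=\Phi-\Phi^\circ$, we obtain from \eqref{weyl}
\begin{equation}\label{diff}
D_t^\circ W_j=E_j-E_j^\circ,\qquad(D^\circ_t+\tau_jD_j^\circ)\Psi=-\tau_j[W_j,\Phi^\circ+\Psi].
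\end{equation}
This is a symmetric hyperbolic system for $(W,\Psi)$, with speeds at most one.

Let $1\le R_0\le R$. For $0\le t\le R$ set $\lambda=R_0+t$, $\Sigma_t=\{\lambda\le r\le4R-t\}$ and
\[
\EE(t)^2=\sum_{k\le3}\lambda^{2k-3}\int_{\Sigma_t}\big(\lambda^2|(\nabla^\circ)^kW|^2+\lambda^4|(\nabla^\circ)^k\Psi|^2\big)\,dx .
\]
The shell $\Sigma_t$ has inner radius $\lambda$ and thickness at least $\lambda/2$. The embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ at scale $\lambda$, together with $|\nabla|f||\le|\nabla^\circ f|$, give
\begin{equation}\label{sob}
\lambda|W|+\lambda^2|\nabla^\circ W|+\lambda^2|\Psi|+\lambda^3|\nabla^\circ\Psi|\les\EE(t)\quad\text{on }\Sigma_t .
\end{equation}

Apply $(\nabla^\circ)^k$, $k\le3$, to \eqref{diff}. The commutators are sums of products of $(\nabla^\circ)^jF^\circ$ with $k-1-j$ derivatives of the unknown, and $|(\nabla^\circ)^jF^\circ|\les\lambda^{-2-j}$ on $\Sigma_t$ by {\bf A1}. In each term coming from $[W_j,\Psi]$, one factor carries at most one derivative and is bounded by \eqref{sob}. Both boundaries of $\Sigma_t$ move into the shell with unit speed, so the boundary terms in the energy identity have a favorable sign. We conclude that
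\[
\frac d{dt}\EE^2\le\frac{C_1}\lambda(\EE^2+\EE^3),
\]
where $C_1$ depends only on $G$ and {\bf A1}. By {\bf A2}, $\EE(0)^2\les R_0^{-2\epsilon}R/R_0$. Hence
\[
\EE(t)\les R_0^{-\epsilon}(R/R_0)^{C_1+1}
\]
for as long as $\EE\le1$.

Choose $\delta\le\frac12$ with $(C_1+5)\delta\le\epsilon/2$, and take $R_0=R^{1-\delta}$. The last bound becomes $\EE\les R^{-4\delta}$. By continuity it holds for all $0\le t\le R$, provided that $R\ge T_0$ and $T_0$ is large.

A point of $\Df$ belongs to $\Sigma_t$ for the choice $R=v$. There $\lambda\ge v^{1-\delta}$ and $v/2\le r\le v$. Thus \eqref{sob} gives $v|W|+v^2|\Psi|+v^3|\nabla^\circ\Psi|\les v^{-\delta}$. Using \eqref{diff} for the time derivative, we obtain
\begin{equation}\label{close}
|F-F^\circ|+v|DF-D^\circ F^\circ|\les v^{-2-\delta}\le|u|v^{-3}\quad\text{in }\Df .
\end{equation}

It remains to check \eqref{far1} and \eqref{far2} for $F^\circ$. The first is part of {\bf A1}. By {\bf A1} and \eqref{nulleq}, the quantities $\phi^\circ_{++}$, $D^\circ_L\phi^\circ_{++}$ and $D^\circ_L(r^2\phi^\circ_{+-})$ vanish on $t=r$. Their $D_t^\circ$ derivatives are $O(r^{-3})$, $O(r^{-4})$ and $O(r^{-2})$ respectively. Integrating in time from $t=r$, at fixed $x$, gives \eqref{far2}.
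\end{proof}

We now fix
\begin{equation}\label{param}
\kappa=\delta/8,\qquad\gamma=1+\kappa .
\end{equation}
By \eqref{FZ} and Proposition \ref{far},
\begin{equation}\label{far3}
|F|_Z\les v^{\gamma-2}\,(|u|/v)^{\gamma/2}\quad\text{in }\Df .
\end{equation}

\subsection{Weighted flux}
Define the near zone, which overlaps $\Df$, by
\[
\Dn=\{t\ge T_0,\ u\ge-6v^{1-\delta/2}\}.
\]
It contains the causal future of each of its points, because $t,u,v$ do not decrease along future causal curves. Its intersection with $\{t\le T\}$ is compact for every $T$. Fix a smooth function $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$.

\begin{proposition}\label{flux}
Uniformly in $p$,
\[
\int_{\NN\cap\Dn}T(Z,\ell)\,s^2\,ds\,d\vartheta\les1 .
\]
\end{proposition}
\begin{proof}
In the $(t,r)$ plane $Z$ is conformal Killing. Since $T$ is trace free, a direct calculation gives
\[
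\pa^\mu(T_{\mu\nu}Z^\nu)=\Big(\frac{h(v)-h(u)}r-h'(v)-h'(u)\Big)T(L,\Lb).
\]
The coefficient equals
\[
-\frac1{2r}\int_u^v(y-u)(v-y)\,h'''(y)\,dy .
\]
The function $h'''(y)=\gamma(\gamma-2)y\jb y^{\gamma-6}(3+(\gamma-1)y^2)$ is odd, and it is non-positive for $y\ge0$. For $y\ge0$ the weight $(y-u)(v-y)$ exceeds its value at $-y$ by $2y(u+v)\ge0$. As $|u|\le v$, the coefficient is non-negative.

Let $\tilde\chi=\chi_0\big(u/(6v^{1-\delta/2})\big)$, which equals $1$ on $\Dn$. Integrate the divergence of $\tilde\chi\,T_{\mu\nu}Z^\nu$ over the part of the causal past of $p$ in $t\ge T_0$. This gives
\[
\int_{\NN\cap\{t\ge T_0\}}\tilde\chi\,T(Z,\ell)\,s^2ds\,d\vartheta\le\int_{t=T_0}\tilde\chi\,T(Z,\pa_t)\,dx+\int_{t\ge T_0}|T_{\mu\nu}Z^\nu\pa^\mu\tilde\chi|\,dx\,dt .
\]
The first integrand on the right has compact support. The second is supported in $\Df$, where $|u|\sim v^{1-\delta/2}$. There Proposition \ref{far} yields $T(Z,L)\les|u|v^{\gamma-5}$ and $T(Z,\Lb)\les v^{\gamma-4}$. Therefore
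\[
|T_{\mu\nu}Z^\nu\pa^\mu\tilde\chi|\les|u|^{-1}T(Z,L)+v^{-1}T(Z,\Lb)\les v^{\gamma-5}.
\]
The second integral is thus at most a multiple of $\int_1^\infty v^{\gamma-2-\delta/2}\,dv$, which is finite by \eqref{param}.
\end{proof}

\section{Proof of the main theorem}
On $\Dn$ define
\[
w=v^{-1}w_0(u),\qquad w_0(u)=\jb{\min(u,0)}^{-\kappa}.
\]
We shall prove that
\begin{equation}\label{goal}
|F|_Z\les w\quad\text{in }\Dn .
\end{equation}
The complement of $\Dn\cup\Df$ in $t\ge0$ is bounded. Theorem \ref{main} therefore follows from \eqref{goal}, \eqref{FZ} and Proposition \ref{far}.

The bound \eqref{goal} holds on the compact set $\Dn\cap\{t\le2T_0\}$. It also holds on $\Dn\cap\Df$, where \eqref{far3} gives $|F|_Z\les v^{\gamma-2-\delta/4}=v^{-1-\kappa}$. Points on the axis are covered by continuity. It remains to consider vertices $p$ with
\begin{equation}\label{vertex}
t_p\ge2T_0,\qquad u_p\ge-v_p^{1-\delta},\qquad r_p>0 .
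\end{equation}

\subsection{The contribution of the charge}
For such $p$ we use \eqref{master} with the smooth cutoff\footnote{The term $U^{1-\delta/2}$ makes $\chi$ almost independent of $v$ where $v\sim U$. Without it the estimate below would lose the gain over $t^{-2}$ inside the light cone.}
\[
\chi=\chi_0\Big(\frac u{b(v)}\Big)\,\chi_0\Big(\frac t{T_0}-3\Big),\qquad b(v)=U^{1-\delta/2}+v^{1-\delta}.
\]
By \eqref{vertex}, $\chi(p)=1$. On $\NN\cap\{t\ge T_0\}$ we have $U\le2v$, and so $b\le3v^{1-\delta/2}$. Hence the restriction of $\chi$ to $\NN$ is supported in $\Dn$.

\begin{lemma}\label{source}
For $i=1,2,3$ we have $\displaystyle\int_{\NN}\big|[\Box,\chi]\psi_i\big|\,d\mu\les w(p)$.
\end{lemma}
\begin{proof}
Write $\psi=\psi_i$. The part of the integral with $t\le2T_0$ lies in a fixed compact set. This set meets $\NN$ only if $U\les1$. In that case the integrand is bounded uniformly in $p$, and by \eqref{measure} and \eqref{avg} the domain has measure $\les v_p^{-1}\les w(p)$.

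For $t\ge2T_0$,
\[
r[\Box,\chi]\psi=-2\chi_uD_L(r\psi)-2\chi_vD_{\Lb}(r\psi)-4\chi_{uv}\,r\psi .
\]
This is supported where $b\le-u\le2b$, hence in $\Df$. There $|\chi_u|\les1/b$, $|\chi_v|\les b'/b$ and $|\chi_{uv}|\les b'/b^2$. We claim that, on this part of $\NN$,
\begin{equation}\label{claim}
|D_L(r\psi)|+b'\,|D_{\Lb}(r\psi)|+\frac{b'}b\,|r\psi|\les v^{\gamma-2-\delta/4}=v^{-1-\kappa}.
\end{equation}
Granting this, \eqref{measure} and \eqref{avg} bound the rest of the integral by a multiple of $v_p^{-1}U^{-\kappa}\le w(p)$.

To prove \eqref{claim}, write $\psi=c\,\phi(X^j\xi,X^{j'}\xi')$ with constant unit vectors $\xi,\xi'$ and $j,j'\in\{0,1\}$. Let $n=j+j'$. The definition of $\eta_1,\eta_2,\eta_3$, together with $U\les v\le v_p$, shows that the constant $c$ satisfies
\[
|c|\les v^{\gamma-2}\ \text{ if }n=2,\qquad|c|\les v^{\gamma-1}\ \text{ if }n\le1 .
\]
The function $r\psi/c$ is a linear combination, with bounded coefficients depending only on $\omega$, of
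\[
\begin{array}{ll}
rv^2\phi_{++},\quad ruv\,\phi_{+-},\quad ru^2\phi_{--}&\text{if }n=2,\\[2pt]
rv\,\phi_{++},\quad r^2\phi_{+-},\quad ru\,\phi_{+-},\quad ru\,\phi_{--}\qquad&\text{if }n=1,\\[2pt]
r\phi_{++},\quad r\phi_{+-},\quad r\phi_{--}&\text{if }n=0 .
\end{array}
\]
In the second line we used $rv=2r^2+ru$. Since $Lu=0$ and $1\le|u|\les v^{1-\delta/2}$, the estimates \eqref{far1} and \eqref{far2} give
\[
|D_L(r\psi)|\les|u|v^{\gamma-3}\les v^{\gamma-2-\delta/2},\qquad|D_{\Lb}(r\psi)|\les v^{\gamma-2}.
\]
As $b'\le v^{-\delta}$, the first two terms in \eqref{claim} obey the stated bound.

For the third term, \eqref{psibounds} and \eqref{far3} give
\[
|r\psi|\les v^{\gamma-1}\Big(\frac{U+b}v\Big)^{\gamma/2}\les v^{\gamma-1}\big((U/v)^{1/2}+v^{-\delta/4}\big).
\]
We have both $b'/b\le v^{-1}$ and $b'/b\le v^{-\delta}U^{\delta/2-1}$. The first bound handles the term $v^{-\delta/4}$. Their geometric mean gives
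\[
\frac{b'}b\,(U/v)^{1/2}\le v^{-1-\delta/2}U^{\delta/4}\les v^{-1-\delta/4}.
\]
This proves \eqref{claim}.
\end{proof}

\subsection{The error terms}
Note that $1/h$ is integrable on $\R$, because $\gamma>1$.

\begin{lemma}\label{kernel}
Let $I\subset\R$ be an interval containing $u_p$, and let $V\ge1$. Put
\[
\Omega=\NN\cap\Dn\cap\{u\in I,\ v\ge V\},\qquad\Theta=\int_I\frac{dy}{h(y)}+V^{-\kappa/2}.
\]
Then, uniformly in $p$, $I$ and $V$,
\[
\int_\Omega(k_1+k_2)\,m\,w\,d\mu\les\Theta^{1/2}\,w(p).
\]
\end{lemma}
\begin{proof}
Put $y=u_p-u\ge0$, so that $v_p-u=y+d$. We split $\Omega$ into
\[
\Omega'=\Omega\cap\{y\ge U/2\},\qquad\Omega''=\Omega\cap\{y<U/2\}.
\]
On $\Omega'$ we have $y\sim U+\jb u$. On $\Omega''$ we have $\jb u\sim U$ and $m\sim1$. On both sets $w_0(u)\le w_0(u_p)$.

\smallskip
\emph{The kernel $k_1$.} We apply the Cauchy--Schwarz inequality and Proposition \ref{flux}, and then \eqref{lu}, \eqref{measure} and \eqref{ratio}. This gives
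\[
\Big(\int_\Omega k_1mw\,d\mu\Big)^2\les\int_\Omega\frac{m^2w^2\,d\mu}{s\,(h(v)\ell(u)+h(u)\ell(v))}\les\frac{w(p)^2}d\iint_\Omega P\,du\,dv,
\]
where
\[
P=\frac{m^2(y+d)^2}{h(v)\,y(y+d)+h(u)(v-u_p)(v_p-v)} .
\]
We show that $d^{-1}\iint_\Omega P\les\Theta$.

On $\Omega'$ we drop the second term of the denominator and use $y+d\le2v_p$. Then
\[
P\les\frac{v_p\,(U+\jb u)^{\kappa}}{h(u)h(v)} .
\]
For fixed $u$ we have $v\ge Y:=\max(1,|u|,|u_p|)\sim U+\jb u$. By \eqref{avg} with $\theta=\kappa$, the contribution of $\Omega'$ is $\les\int_Idu/h(u)$.

On $\Omega''\cap\{y\ge d\}$ we have $P\les1/h(v)$. If this set is not empty, then $d\le U/2$, so that $V\le v\sim U$ on it. Its contribution is $\les U^{1-\gamma}\les V^{-\kappa}$.

On $\Omega''\cap\{y\le d\}$ let $z=\min(v-u_p,v_p-v)$. Then $(v-u_p)(v_p-v)\ge zd/2$, and
\[
P\les\frac d{h(v)y+U^\gamma z}\les\frac d{(h(v)\,U^\gamma\,yz)^{1/2}} .
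\]
After integration over $0\le y\le U$, the contribution is at most a multiple of
\[
\int_{\max(V,|u_p|)}^{v_p}v^{-\gamma/2}z^{-1/2}\,dv\les V^{-\kappa/2}.
\]
Indeed each range $N\le v\le2N$ contributes $O(N^{(1-\gamma)/2})$. This completes the estimate for $k_1$.

\smallskip
\emph{The kernel $k_2$.} Let $f(\vartheta)$ be the integral of $s^2T(Z,\ell)$ over the part of the generator $\vartheta$ which lies in $\Dn$. By Proposition \ref{flux}, $\int f\,d\vartheta\les1$. The segment from $p$ to any point of $\Omega$ lies in $\Dn$. By \eqref{CS},
\[
T(\ell,\ell)\le T(Z,\ell)\Big(\frac{\ell(u)}{h(u)}+\frac{\ell(v)}{h(v)}\Big).
\]
The Cauchy--Schwarz inequality along that segment therefore gives
\[
a^2\le f(\vartheta)\,(\Lambda_1+\Lambda_2),\qquad\Lambda_1=\int_u^{u_p}\frac{du'}{h(u')},\quad\Lambda_2=\int_v^{v_p}\frac{dv'}{h(v')} .
\]
Since $\Theta\les1$, it suffices to prove that
\begin{equation}\label{ray}
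\int(\Lambda_1+\Lambda_2)\,m\,\frac{w_0(u)}{w_0(u_p)}\,\frac{v_p\,ds}{s\,v}\les\Theta,
\end{equation}
where the integral is over the part in $\Omega$ of any generator with $\vartheta\ne\pm\omega_p$. On such a generator $u$ is strictly monotone, and \eqref{lu} and \eqref{ratio} give
\begin{equation}\label{dsdu}
\frac{v_p\,ds}{s\,v}\le\frac{2\,|du|}y .
\end{equation}

On $\Omega'$ we use $\Lambda_1+\Lambda_2\les\Theta$. By \eqref{dsdu}, what remains is at most a multiple of
\begin{multline*}
\int_{-\infty}^{u_p}\frac{w_0(u)}{w_0(u_p)}\,\frac{du}{\jb u^{\gamma/2}(U+\jb u)^{1-\gamma/2}}\\
\les U^{\gamma/2-1}\int_{-U}^U\frac{du}{\jb u^{\gamma/2}}+U^\kappa\int_{-\infty}^{-U}\frac{du}{|u|^{1+\kappa}}\les1 .
\end{multline*}

On $\Omega''$ we have $\Lambda_1\les y/h(u)$. By \eqref{dsdu} this term contributes $\les\int_Idu/h(u)$.

There remains $\Lambda_2$ on $\Omega''$. If $s\le v_p/4$, then $v\ge v_p-2s\ge v_p/2$ and $\Lambda_2\les s\,v_p^{-\gamma}$. This range contributes $\les v_p^{-\kappa}\le V^{-\kappa}$. If $s\ge v_p/4$, we use $\Lambda_2\les v^{1-\gamma}$ and $v\ge\max(t,V)$. This range contributes
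\[
\les\int_0^\infty\max(t,V)^{-\gamma}\,dt\les V^{-\kappa}.
\]
This proves \eqref{ray} and the lemma.
\end{proof}

\subsection{End of the proof}
By \eqref{master} and Lemma \ref{source}, every vertex satisfying \eqref{vertex} obeys
\begin{equation}\label{final}
|F|_Z(p)\le C\,w(p)+C\int_{\NN\cap\Dn}(k_1+k_2)\,m\,|F|_Z\,d\mu .
\end{equation}
Let $\nu>0$ be a small number. Choose $V\ge1$ with $V^{-\kappa/2}\le\nu$. Choose also a finite sequence $-\infty=y_0<y_1<\dots<y_n=\infty$ such that the integral of $1/h$ over each interval $I_j=(y_{j-1},y_j]$ is at most $\nu$. Given $T_*<\infty$, put $M_0=0$ and
\[
M_j=\sup\big\{|F|_Z/w:\ (t,x)\in\Dn,\ t\le T_*,\ u\le y_j\big\},
\]
with $M_j=0$ if the set is empty. These numbers are finite by compactness. For the same reason $|F|_Z\le C_Vw$ on $\Dn\cap\{v\le V\}$, with $C_V$ independent of $T_*$.

Let $p$ satisfy \eqref{vertex}, with $t_p\le T_*$ and $u_p\in I_j$. We split the domain of integration in \eqref{final} into three parts:
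\[
\{v\le V\},\qquad\{v>V,\ u\le y_{j-1}\},\qquad\{v>V,\ u\in I_j\}.
\]
To the first two we apply Lemma \ref{kernel} with $\R$ and $1$ in place of $I$ and $V$. To the third we apply it with $I_j$ and $V$. Together with the points treated before \eqref{vertex}, this gives
\[
M_j\le C'(1+C_V+M_{j-1})+C'\nu^{1/2}M_j,
\]
where $C'$ is independent of $\nu$, $j$ and $T_*$. Fix $\nu$ so that $C'\nu^{1/2}\le\frac12$. After $n$ steps we obtain a bound for $M_n$ which does not depend on $T_*$. This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\section{Open questions}
Our exponent $\kappa$ deteriorates as the charge grows, because the proof of Proposition \ref{far} allows the Coulomb field to amplify a perturbation at every dyadic scale of $v/|u|$. For a dyon at rest we expect the amplification to stop once $v/|u|$ is large compared with the charge, and any $\kappa<\min(\epsilon,1)$ to be admissible. It would also be natural to include a massless Higgs field, as in \cite{WYY}. Its current adds terms to \eqref{scalar} and to the transport equation for $Q$ which we have not estimated.

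A more serious question concerns data which satisfy only $|D^kF|\les r^{-2-k}$, without approaching a Coulomb field. Such data can emit incoming radiation with $\alpha\sim v^{-2}$. The flux in Proposition \ref{flux} is then unbounded for every $\gamma>1$, and the interior of the light cone is driven at critical strength on all scales. We do not know whether $|F|\les\jb v^{-1}\jb u^{-1}$ survives in that case, even up to logarithms.

\end{document}
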